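\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Optimal Profit Guarantees without a Prior}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A seller evaluates a mechanism by its lowest profit across all information structures and all equilibria. The mechanisms known to maximize this guarantee are tailored to the prior distribution of values. We show that a seller with two or more buyers does not need to know the prior: for every $\varepsilon>0$, one finite mechanism comes within $\varepsilon$ of the optimal guarantee for all priors at once. The result covers quasilinear allocation problems with finitely many value profiles, and the common value auction with an arbitrary distribution on a bounded interval. With an iso-elastic production cost, we also remove all bounds on the values and obtain the optimal profit share in closed form. For quadratic cost and $n\geq 2$ buyers it is $n/(n+1)$, the same as when the expected value is known. For a single buyer it is $1/4$.

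\medskip
\noindent\textsc{JEL Classification:} D44, D47, D82, D83.
\end{abstract}

\newpage

\section{Introduction}

\subsection{Motivation}

Auction houses and online platforms fix their rules before they learn who will participate and what the participants know. The theory of informationally robust mechanism design takes this constraint as its starting point. Following Bergemann, Brooks and Morris (2016), Du (2018) and Brooks and Du (2021a, 2024), it ranks mechanisms by their \emph{profit guarantee}, the lowest expected profit across all information structures of the buyers and all equilibria.

The theory retains one demanding assumption. The seller knows the prior distribution of values, or at least its mean, and the optimal mechanism is computed from it. A seller who cannot describe the information of her buyers will often lack this knowledge too. We ask how much of the optimal guarantee she must then give up. With one buyer, the loss is known to be substantial. With a fixed number of two or more buyers, the question has to our knowledge been open. We show that the loss can be made arbitrarily small, uniformly across priors.

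It is tempting to ask the buyers for the prior and to punish them if they disagree. There are three difficulties. First, the buyers can agree on a false report, and a guarantee must hold in every equilibrium. Second, when values are interdependent the prior cannot be inferred from behavior, since variation in the values that no buyer observes has no effect on any equilibrium. Third, the information structure is chosen after the mechanism. A finite mechanism must therefore work for arbitrarily large type spaces, including those in which higher-order expectations converge arbitrarily slowly.

Our mechanism makes no attempt to learn the prior. The buyers bid in several candidate mechanisms at once. For small stakes, they forecast the profit of each candidate in a beauty contest. They then vote on the candidate to be run, and each vote is checked against the forecast of another buyer. We show that in every equilibrium the seller earns almost as much as the best candidate, with an error bound that does not depend on the information structure (Theorem \ref{th:select}). A finite list of candidates suffices for all priors, and so a single mechanism approaches the optimal guarantee for each of them (Theorem \ref{th:main}). This includes the common value auction of Brooks and Du (2021a).

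A finite mechanism still refers to a bound on the values. We remove this bound for a seller who produces a divisible good at a cost with constant elasticity $\eta$. Each buyer submits an order and a forecast. His unit price depends on the total order and on the forecast of his neighbor, and it carries a small constant mark-up. The mechanism depends only on $\eta$, on the number of buyers $n$, and on the desired accuracy. For $n\geq2$ it guarantees a share arbitrarily close to
\begin{equation}\label{eq:rho}
\rho_n=\left(\frac{n^{\eta}\,\Gamma(n)}{\Gamma(n+\eta)}\right)^{\frac{1}{\eta-1}}
\end{equation}
of the surplus at the expected value (Theorem \ref{th:share}). No mechanism guarantees a larger share, even if it may depend on the prior and on the information structure (Theorem \ref{th:upper}).

\subsection{Related Literature}

Brooks and Du (2021a) show that a proportional auction maximizes the guarantee for a known distribution of a common value. Brooks and Du (2021b) assume that the expected values and a bound on the support are known, and Brooks and Du (2024) study general environments with a known prior. Dependence on the prior has been addressed in two ways. Du (2018) and Brooks and Du (2021a) obtain the full surplus in the limit of many buyers, and the latter paper bounds the profit when the prior is misspecified. Our results hold for each $n\geq 2$ and need no initial estimate of the prior. The benchmark tariff and the worst-case information structure in Section \ref{sec:prod} adapt two techniques of Brooks and Du (2021a): proportional transfers that solve a differential equation, and independent exponential signals.

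Bergemann and Schlag (2008) determine the minmax regret with one buyer, and Hartline (2026) surveys ratio guarantees. Bergemann, Heumann and Morris (2023) show that with one buyer and an iso-elastic cost, a constant mark-up gives the best prior-free profit share. We use their tariff to elicit forecasts in Section \ref{sec:prod}, and their two main theorems for the case $n=1$.

The folk argument that a designer can obtain the prior from the agents is discussed by B\"orgers (2015, Chapter 10). Caillaud and Robert (2005) implement the optimal private value auction for an uninformed seller, and Chen, Li and Li (2017) obtain constant approximations from dispersed knowledge of the distributions. Closest to our approach are two papers by Brooks. Brooks (2013a) surveys the bidders in a private value auction and uses the answers of the losers to set the reserve price of the winner. Brooks (2013b) strengthens the folk argument so that it does not rest on favorable equilibrium selection. The idea of using one buyer's report to set the terms for another comes from this literature. Our contribution is a loss that is uniformly small across all priors, information structures and equilibria, with interdependent values and relative to the optimal guarantee.

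The forecasting game is a beauty contest as in Morris and Shin (2002). Samet (1998) shows that iterated expectations converge to the prior expectation, and Golub and Morris (2017) develop the connection with coordination games. We cannot rely on this convergence, because it is not uniform. We use instead a convexity inequality that holds at every strength of the coordination motive. The combination of small-probability lotteries with fines goes back to Abreu and Matsushima (1992).

\section{Model}\label{sec:model}

A seller faces $n$ buyers and chooses an allocation $y$ from a finite set $\mathcal Y$ at cost $c(y)\geq 0$. Buyer $i$ pays $t_i\in\R$ and obtains utility $v_i(y)-t_i$. The value profile $v=(v_i(y))_{i,y}$ lies in a compact set $V\subset\R^{n\times\mathcal Y}$. There is a status quo $y_0$ with $c(y_0)=0$ and $v_i(y_0)=0$ for all $i$ and $v$. Values may be negative, and the model allows for multiple goods, public goods and externalities.

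An \emph{information structure} consists of finite signal sets $\mathcal S_i$ and a joint distribution of the signals and $v$. It is commonly known among the buyers, and buyer $i$ observes only $s_i\in\mathcal S_i$. The marginal distribution $F\in\Delta(V)$ of $v$ is the \emph{prior}.

A \emph{mechanism} $M$ consists of finite message sets $\mathcal A_i$ and assigns a lottery over $\mathcal Y$ and a vector of transfers to each message profile $a$. We write $u_i(a,v)$ for the expected utility of buyer $i$, and $\pi(a)$ for the sum of the transfers less the expected cost. As in Brooks and Du (2021a, 2024), every mechanism must be \emph{participation secure}: each buyer has a \emph{secure message} that gives him nonnegative utility for all $a_{-i}$ and all $v$.

An equilibrium is a Bayes Nash equilibrium, possibly in mixed strategies. In a $\tau$-\emph{equilibrium}, no buyer can raise his ex ante utility by more than $\tau$. The guarantee $\Pi(M,F)$ is the infimum of $\E[\pi]$ across all information structures with prior $F$ and all equilibria of $M$. The optimal guarantee of a seller who knows $F$ is
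\begin{equation*}
\Pi^*(F)\triangleq\sup_M\ \Pi(M,F).
\end{equation*}
Let $\bar v\triangleq\max_{v,y}\sum_i v_i(y)$. Since buyers can secure zero, no equilibrium yields a profit above $\bar v$. Thus $0\leq\Pi^*(F)\leq\bar v$.

\section{A Prior-Free Mechanism}\label{sec:free}

\subsection{A Minmax Regret Problem}

The cost of not knowing the prior is the value of the problem
\begin{equation}\label{eq:regret}
\inf_M\ \sup_{F\in\Delta(V)}\ \left\{\Pi^*(F)-\Pi(M,F)\right\}.\tag{A}
\end{equation}

With a single buyer this value can be positive. Suppose that one costless good is for sale, and that the prior is concentrated either at $1/2$ or at $1$. The optimal guarantees are $1/2$ and $1$. If the low type pays $t$ in a mechanism, he receives the good with probability at least $2t$. The high type then obtains at least $t$ by imitation and pays at most $1-t$. The two regrets add up to at least $1/2$, so \eqref{eq:regret} is at least $1/4$.

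From now on in this section $n\geq 2$. We place the buyers on a circle and identify $n+1$ with $1$.

\subsection{Forecasts and Votes}

We first show how the seller can do as well as the best member of a list of mechanisms $M^1,\dots,M^K$. Let $u_i^k$ and $\pi^k$ be the payoffs in $M^k$. We choose the unit of money so that $|u_i^k|\leq1$ and $|\pi^k|\leq 1$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the $\ell_1$ norm on $\R^K$.

The construction has two parameters, $\delta\in(0,1/4]$ and $\beta\in[1/2,1)$. Let $\mathcal Z$ be the simplex of probability vectors in $\R^K$, and define
\begin{equation*}
\Phi(x)\triangleq\max_{z\in\mathcal Z}\left\{z\cdot x-\frac{\delta}{2}|z|^2\right\}.
\end{equation*}
The maximizer $\psi(x)$ is the projection of $x/\delta$ on $\mathcal Z$. It is a smooth substitute for choosing the largest coordinate of $x$, and it satisfies
\begin{gather}
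|\psi(x)-\psi(x')|\leq |x-x'|/\delta,\qquad \psi(x)\cdot x\geq\max_k x_k-\delta/2,\label{eq:psi1}\\
\psi(x)\cdot(x-x')\geq\Phi(x)-\Phi(x').\label{eq:psi2}
\end{gather}
The last inequality holds because $\psi(x)$ is feasible in the problem that defines $\Phi(x')$. Finally, let $X\subset[-1,1]^K$ be a finite set such that every point of the cube is within Euclidean distance $(1-\beta)^2$ of $X$.

In the \emph{forecast and vote mechanism}, buyer $i$ simultaneously submits:
\begin{enumerate}
\item a message $a_i^k$ for each mechanism $M^k$;
\item a forecast $x_i\in X$;
\item a vote $z_i\in\psi(X)$, or an abstention $z_i=0$.
\end{enumerate}
The seller runs $M^k$ on the messages $a^k$ with probability
\begin{equation*}
w_k=\frac{\delta}{K}+(1-\delta)\zeta_k,\qquad\text{where }\zeta_k\triangleq\min_j z_{jk}.
\end{equation*}
With the remaining probability she keeps the status quo. She also computes the vector of hypothetical profits $r\triangleq(\pi^1(a^1),\dots,\pi^K(a^K))$ and makes two side payments. For his forecast, buyer $i$ receives the score
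\begin{equation}\label{eq:score}
\delta^2\left(1-\frac{\left|x_i-(1-\beta)r-\beta x_{i+1}\right|^2}{4K}\right)\in[0,\delta^2].
\end{equation}
Unless he abstains, he also receives a bonus less a fine,
\begin{equation}\label{eq:vote}
4\delta-2\left\|z_i-\psi(x_{i+1})\right\|.
\end{equation}

The mechanism is finite. It is participation secure, because a buyer can abstain and send a secure message to every $M^k$.

\begin{theorem}[Selection without a Prior]\label{th:select}\quad\newline
Let $n\geq2$ and $\varepsilon>0$. There exist $\delta$ and $\beta$ such that, under every information structure and in every equilibrium of the forecast and vote mechanism:
\begin{enumerate}
\item[(i)] for each $k$, the messages $a^k$ form an $\varepsilon$-equilibrium of $M^k$;
\item[(ii)] expected profit is at least $\max_k\E[\pi^k(a^k)]-\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
We choose $\delta$ so that $3K\delta\leq\varepsilon$ and $(5n+4)\delta\leq\varepsilon$, and then $\beta$ so that
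\begin{equation}\label{eq:beta}
\left(n+\frac1\delta\right)\frac{3nK}{\delta}\sqrt{1-\beta}\leq\delta^2.
\end{equation}
In particular $1-\beta\leq\delta^2$. Fix an information structure and an equilibrium. Let $\E_i$ be the expectation conditional on the signal and the realized message of buyer $i$. Given his signal, his message is independent of $v$ and of the other messages, and it is a best response.

\emph{Step 1: forecasts.} The forecast $x_i$ enters the utility of buyer $i$ only through \eqref{eq:score}. It is therefore a point of $X$ closest to the conditional mean of its target:
\begin{equation*}
x_i=\E_i\left[(1-\beta)r+\beta x_{i+1}\right]+e_i,\qquad |e_i|\leq(1-\beta)^2.
\end{equation*}
For any $g:X\rightarrow\R^K$, we take the inner product with $g(x_i)$, take expectations and sum over the buyers:
\begin{equation}\label{eq:key}
(1-\beta)\sum_i\E[g(x_i)\cdot(r-x_i)]=\beta\sum_i\E[g(x_i)\cdot(x_i-x_{i+1})]-\sum_i\E[g(x_i)\cdot e_i].
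\end{equation}

We apply this identity three times. With $g(x)=x$, the first sum on the right equals $\frac12\sum_i\E|x_i-x_{i+1}|^2$. As $x_i\cdot(r-x_i)\leq K$, $x_i\cdot e_i\leq K(1-\beta)$ and $\beta\geq1/2$, we obtain
\begin{equation*}
\sum_i\E|x_i-x_{i+1}|^2\leq 8nK(1-\beta).
\end{equation*}
By \eqref{eq:psi1} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:agree}
\sum_i\E\|\psi(x_i)-\psi(x_{i+1})\|\leq\frac{3nK}{\delta}\sqrt{1-\beta}.
\end{equation}

With $g=\psi$, the first sum on the right of \eqref{eq:key} is nonnegative, because the lower bounds in \eqref{eq:psi2} cancel around the circle. Hence
\begin{equation*}
\frac1n\sum_i\E[\psi(x_i)\cdot r]\geq\frac1n\sum_i\E[\psi(x_i)\cdot x_i]-(1-\beta).
\end{equation*}
With $g$ constant and equal to the $k$th unit vector, that sum vanishes, and $\frac1n\sum_i\E[x_{ik}]\geq\E[r_k]-(1-\beta)$. Combining these two inequalities with \eqref{eq:psi1} gives
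\begin{equation}\label{eq:calib}
\frac1n\sum_i\E[\psi(x_i)\cdot r]\geq\max_k\E[r_k]-\frac\delta2-2\delta^2.
\end{equation}

\emph{Step 2: votes.} Let $\ell_i\triangleq\|z_i-\psi(x_i)\|$ and $d_i\triangleq\E_i\|\psi(x_i)-\psi(x_{i+1})\|$. We claim that $\ell_i\leq d_i/\delta$.

Suppose that buyer $i$ votes. Changing his vote to $\psi(x_i)$ changes $w$ by at most $\ell_i$ in the $\ell_1$ norm, and so costs him at most $\ell_i$ in the listed mechanisms. It changes his expected fine from at least $2(\ell_i-d_i)$ to $2d_i$. Since the deviation is not profitable, $\ell_i\leq4d_i\leq d_i/\delta$.

Suppose that he abstains. Then $\ell_i=1$, $\zeta=0$, and his utility is at most $\delta+\delta^2\leq2\delta$. By sending secure messages and voting $\psi(x_i)$, he would obtain at least $4\delta-2d_i$. Hence $d_i\geq\delta$, which proves the claim.

For every $i$, the triangle inequality yields
\begin{equation*}
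\|\zeta-\psi(x_i)\|\leq\sum_j\|z_j-\psi(x_i)\|\leq\sum_j\ell_j+n\sum_j\|\psi(x_j)-\psi(x_{j+1})\|.
\end{equation*}
The claim, \eqref{eq:agree} and \eqref{eq:beta} now give
\begin{equation}\label{eq:known}
\E\|\zeta-\psi(x_i)\|\leq\delta^2.
\end{equation}

\emph{Step 3: play in the listed mechanisms.} Fix $i$ and $k$. Let $b(s_i)$ be a best response in $M^k$ to the strategies by which the other buyers choose $a^k_{-i}$, and let
\begin{equation*}
B\triangleq u_i^k(b(s_i),a_{-i}^k,v)-u_i^k(a^k,v).
\end{equation*}
Then $|B|\leq2$ and $\E_i[B]\geq0$. Replacing $a_i^k$ by $b(s_i)$ affects neither $w$ nor \eqref{eq:vote}, and it changes the score by at most $\delta^2$. Thus $\E_i[w_kB]\leq\delta^2$.

The number $\bar w\triangleq\delta/K+(1-\delta)\psi_k(x_i)$ is known to buyer $i$ and is at least $\delta/K$. Therefore
\begin{equation*}
\frac{\delta}{K}\,\E_i[B]\leq\E_i[\bar wB]\leq\delta^2+2\,\E_i|\zeta_k-\psi_k(x_i)|.
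\end{equation*}
By \eqref{eq:known}, $\E[B]\leq3K\delta\leq\varepsilon$. This proves (i).

\emph{Step 4: profit.} The side payments to each buyer are at most $5\delta$, and $\|w-\zeta\|\leq2\delta$. By \eqref{eq:known} and \eqref{eq:calib}, expected profit is at least
\begin{equation*}
\E[w\cdot r]-5n\delta\geq\frac1n\sum_i\E[\psi(x_i)\cdot r]-2\delta-\delta^2-5n\delta\geq\max_k\E[r_k]-(5n+4)\delta.
\end{equation*}
This proves (ii).
\end{proof}

The forecasts need not be close to the ex ante profits $\E[r]$. What the seller needs is \eqref{eq:calib}: acting on the forecasts is nearly as good as committing to the best candidate. A large $\beta$ serves only to make the buyers agree.

The separation of forecasts from votes also matters. A buyer's forecast has no direct effect on the allocation, so small stakes are enough to discipline it. His vote does affect the allocation and needs a large fine, but the expected fine is small because the forecasts agree.

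\subsection{The Optimal Guarantee for Every Prior}

It remains to find a finite list that contains a good mechanism for every prior. For this, the optimal guarantee must not jump upward when the prior is perturbed. We give $\Delta(V)$ the topology of weak convergence.

\begin{proposition}[Upper Semicontinuity]\label{pr:usc}\quad\newline
Suppose that $V$ is finite or a line segment. If $F_j\rightarrow F$, then $\limsup_j\Pi^*(F_j)\leq\Pi^*(F)$.
\end{proposition}

\begin{proof}
If $V$ is finite, we can write $F_j=(1-\alpha_j)F+\alpha_jF_j'$ with $F_j'\in\Delta(V)$ and $\alpha_j\rightarrow0$. Consider information structures in which the buyers learn publicly which component was drawn. They show that $\Pi(M,F_j)\leq(1-\alpha_j)\Pi(M,F)+\alpha_j\bar v$ for every $M$, and the result follows.

Now let $V=\{v(\theta):\theta\in[0,1]\}$ with $v(\cdot)$ affine, and identify a prior with the distribution of $\theta$. Let $m_j$ and $m$ be the means of $F_j$ and $F$. Fix $\alpha\in(0,1)$ and set $\hat\theta_j\triangleq m+(m_j-m)/\alpha$. Then $\hat\theta_j\rightarrow m$, and $\hat\theta_j\in[0,1]$ for large $j$, also when $m\in\{0,1\}$. Let $H_j$ be the distribution of $(1-\alpha)\theta+\alpha\hat\theta_j$ when $\theta\sim F$. Its mean is $m_j$.

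We first show that for large $j$ and all $k\in\R$,
\begin{equation}\label{eq:cx}
\E_{F_j}(\theta-k)^+\geq\E_{H_j}(\theta-k)^+.
\end{equation}
If all the mass of $H_j$ lies on one side of $k$, this is Jensen's inequality. That settles the case of a degenerate $F$. Otherwise, let $[\theta_0,\theta_1]$ be the convex hull of the support of $F$. For large $j$ the supports of the $H_j$ lie in a fixed compact interval $J\subset(\theta_0,\theta_1)$, and only $k\in J$ remain. Both sides of \eqref{eq:cx} converge uniformly on $J$. By convexity, the difference of the limits satisfies
\begin{equation*}
\E_F(\theta-k)^+-\E_F\big((1-\alpha)\theta+\alpha m-k\big)^+\geq\alpha\left(\E_F(\theta-k)^+-(m-k)^+\right).
\end{equation*}
The right side is continuous and strictly positive on $J$, since $F$ has mass on both sides of each $k\in J$. This proves \eqref{eq:cx}.

By Strassen (1965), equal means and \eqref{eq:cx} imply that a draw from $F_j$ can be obtained by adding noise with conditional mean zero to a draw from $H_j$. Take any information structure with prior $H_j$ and add such noise, independently of the signals given the draw. Utilities are affine in $\theta$, so equilibria and profits are unchanged. Hence $\Pi(M,F_j)\leq\Pi(M,H_j)$ for every $M$.

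Next let $\hat v\triangleq v(\hat\theta_j)$. Define $M'$ by keeping the allocation rule of $M$ and charging $t_i'=(t_i-\alpha\E[\hat v_i(y)])/(1-\alpha)$, where the expectation is over the allocation lottery. Then
\begin{equation*}
(1-\alpha)u_i'(a,v)=u_i\big(a,(1-\alpha)v+\alpha\hat v\big),\qquad(1-\alpha)\pi'(a)\geq\pi(a)-\alpha\bar v.
\end{equation*}
So $M'$ is participation secure, and each equilibrium of $M'$ under an information structure with prior $F$ is an equilibrium of $M$ under the corresponding structure with prior $H_j$. It follows that
\begin{equation*}
\Pi(M,F_j)\leq\Pi(M,H_j)\leq(1-\alpha)\Pi(M',F)+\alpha\bar v\leq\Pi^*(F)+\alpha\bar v.
\end{equation*}
We take the supremum over $M$, and let $j\rightarrow\infty$ and then $\alpha\rightarrow0$.
\end{proof}

We can now solve problem \eqref{eq:regret}.

\begin{theorem}[Optimal Guarantee for Every Prior]\label{th:main}\quad\newline
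Let $n\geq2$, and let $V$ be finite or a line segment. For every $\varepsilon>0$ there is a finite participation secure mechanism $M$ such that
\begin{equation*}
\Pi(M,F)\geq\Pi^*(F)-\varepsilon\qquad\text{for all }F\in\Delta(V).
\end{equation*}
\end{theorem}

\begin{proof}
For each $F$, choose $M_F$ with $\Pi(M_F,F)>\Pi^*(F)-\varepsilon/2$. We claim that there are an open neighborhood $U_F$ of $F$ and a number $\tau_F>0$ with the following property. Under any information structure with a prior $F'\in U_F$, every $\tau_F$-equilibrium of $M_F$ yields a profit of at least $\Pi^*(F')-\varepsilon/2$.

If not, there are priors $F_j\rightarrow F$ and $\tau_j$-equilibria, with $\tau_j\rightarrow0$, whose profits are below $\Pi^*(F_j)-\varepsilon/2$. Let $\nu_j$ be the induced distribution of $(a,v)$. For every buyer $i$ and every map $f:\mathcal A_i\rightarrow\mathcal A_i$,
\begin{equation*}
\E_{\nu_j}\left[u_i(f(a_i),a_{-i},v)-u_i(a,v)\right]\leq\tau_j.
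\end{equation*}
Along a subsequence, $\nu_j$ converges to a distribution $\nu$ with marginal $F$ that satisfies these inequalities with zero on the right. As in Bergemann and Morris (2016), we regard $\nu$ as an information structure with signal sets $\mathcal A_i$, under which it is an equilibrium to send one's signal. By Proposition \ref{pr:usc}, the profit in this equilibrium is at most $\Pi^*(F)-\varepsilon/2$. This contradicts the choice of $M_F$ and proves the claim.

Since $\Delta(V)$ is compact, finitely many neighborhoods $U_{F^1},\dots,U_{F^K}$ cover it. We apply Theorem \ref{th:select} to the list $M_{F^1},\dots,M_{F^K}$ with tolerance $\min\{\varepsilon/2,\tau_{F^1},\dots,\tau_{F^K}\}$.

Consider any prior $F$, say $F\in U_{F^k}$, any information structure with this prior, and any equilibrium of the resulting mechanism. By part (i) and the claim, $\E[\pi^k]\geq\Pi^*(F)-\varepsilon/2$. By part (ii), expected profit is at least $\Pi^*(F)-\varepsilon$.
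\end{proof}

The value of \eqref{eq:regret} is therefore zero. The proof uses the assumption on $V$ only through Proposition \ref{pr:usc}, and it does not require the optimal mechanism for any prior to be known in closed form. In the leading application, $\mathcal Y=\{0,1,\dots,n\}$ names the winner of a single good, and $v_i(y)$ equals $\theta$ if $y=i$ and zero otherwise. The set $V$ is then a line segment.

\begin{corollary}[Common Value Auctions]\quad\newline
Suppose that $n\geq2$ buyers have a common value in $[0,1]$ for one good. For every $\varepsilon>0$, one finite auction comes within $\varepsilon$ of the optimal guarantee for every distribution of the value.
\end{corollary}

Brooks and Du (2021a) show that finite mechanisms approach the guarantee of their proportional auction. A seller who knows only the range of the value can thus match that guarantee up to $\varepsilon$, for all the priors that they consider.

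\section{Production and Unbounded Values}\label{sec:prod}

We now turn to a seller who does not even know the order of magnitude of the values. She supplies quantities $q_i\geq0$ of a divisible good at cost $c(\sum_iq_i)$, where $c(Q)=Q^\eta/\eta$ and $\eta>1$. Buyer $i$ has utility $v_iq_i-t_i$. The values $v\in\R^n_+$ may have any joint distribution for which
\begin{equation*}
m\triangleq\frac1n\sum_i\E[v_i]
\end{equation*}
is positive and finite. With $p\triangleq\eta/(\eta-1)$, the surplus at the expected value is
\begin{equation*}
S(m)\triangleq\max_{Q\geq0}\{mQ-c(Q)\}=\frac{m^p}{p}.
\end{equation*}
When the buyers have the same expected value, $S(m)$ is all the surplus there is if they are uninformed.

Signal sets remain finite, but message sets may now be arbitrary measurable spaces. Lotteries over quantities can be replaced by their means, which only lowers the cost. We require quantities and transfers to be integrable in an equilibrium. A mechanism must be participation secure and must have an equilibrium under every information structure. Its \emph{profit share} is the infimum of $\E[\pi]/S(m)$ across all priors, information structures and equilibria.

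\subsection{A Benchmark Tariff}

We begin with a tariff for a seller who knows $m$. Let $Z_n$ be the sum of $n$ independent standard exponential variables, and let
\begin{equation*}
\mu_n\triangleq\E[Z_n^\eta]=\frac{\Gamma(n+\eta)}{\Gamma(n)},\qquad\bar c\triangleq\E[c(Z_n)]=\frac{\mu_n}{\eta}.
\end{equation*}
The share in \eqref{eq:rho} is $\rho_n=n^p\mu_n^{1-p}$. For a total order $A>0$ and a scale $\lambda>0$, we define a unit price by
\begin{equation*}
P(A,1)\triangleq A^{-n}e^{A}\int_0^Ay^{n-1}e^{-y}\big(\bar c-c(y)\big)\,dy,\qquad P(A,\lambda)\triangleq\lambda^{\eta-1}P(A/\lambda,1),
\end{equation*}
and we write $R\triangleq A\,\partial P/\partial A$.

\begin{proposition}[Benchmark Tariff]\label{pr:tariff}\quad\newline
The functions $P$ and $R$ extend to continuous functions on $\R^2_+$ that are homogeneous of degree $\eta-1$. They satisfy
\begin{equation*}
P(A,0)=\frac{A^{\eta-1}}{\eta},\qquad R(A,0)=\frac{\eta-1}{\eta}A^{\eta-1},\qquad R(0,\lambda)=0.
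\end{equation*}
The price $P$ is strictly positive away from the origin, and
\begin{equation}\label{eq:ode}
AP-c(A)=\lambda(nP+R)-\bar c\,\lambda^\eta.
\end{equation}
\end{proposition}

\begin{proof}
A change of variables gives $P(A,1)=\int_0^1y^{n-1}e^{A(1-y)}(\bar c-c(Ay))\,dy$. This is continuously differentiable on $[0,\infty)$, with $P(0,1)=\bar c/n>0$ and $R(0,1)=0$. The integral in the definition of $P(A,1)$ first rises and then falls to zero as $A\rightarrow\infty$, so $P(A,1)>0$. Differentiating $A^ne^{-A}P(A,1)$ yields \eqref{eq:ode} for $\lambda=1$, and rescaling yields it for $\lambda>0$.

Because the integral over $(0,\infty)$ vanishes, we have as $A\rightarrow\infty$:
\begin{align*}
AP(A,1)&=\int_0^\infty\left(1+\frac zA\right)^{n-1}e^{-z}\big(c(A+z)-\bar c\big)\,dz\\
&=c(A)\left(1+\frac{n-1+\eta}{A}+O(A^{-2})\right)+O(1).
\end{align*}
Hence $P(A,1)/A^{\eta-1}\rightarrow1/\eta$. Substituting the expansion in \eqref{eq:ode} gives $R(A,1)/A^{\eta-1}\rightarrow(\eta-1)/\eta$. These limits provide the continuous extension to $\lambda=0<A$, and homogeneity gives continuity at the origin.
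\end{proof}

If buyer $i$ orders $a_i$ and pays $a_iP(A,\lambda)$, with $A=\sum_ja_j$, his marginal payment is $P+(a_i/A)R$. We read the second term as zero when $A=0$. The marginal payment is then continuous in $(a,\lambda)$, and the marginal payments sum to $nP+R$.

In equilibrium no buyer wishes to raise his order, so $\E[nP+R]\geq nm$. By \eqref{eq:ode}, expected profit is at least $\lambda nm-\bar c\lambda^\eta$. The function
\begin{equation}\label{eq:lambda}
\lambda(x)\triangleq\frac{\rho_n}{n}x^{p-1}\qquad\text{satisfies}\qquad\bar c\,\lambda(x)^\eta=\frac{\rho_n}{\eta}x^p.
\end{equation}
A seller who knows $m$ can therefore guarantee $\rho_nS(m)$ with the scale $\lambda(m)$, for every $n\geq1$.

\subsection{A Mark-Up Mechanism with Forecasts}

Without knowledge of $m$, the seller lets each buyer set the scale for another. Buyer $i$ submits an order $a_i\geq0$ and a forecast $x_i\geq0$. For parameters $\kappa,\gamma>0$ and $\beta\in(0,1)$, his quantity and transfer are
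\begin{align}
q_i&=a_i+\gamma(1-\beta)x_i^{p-1},\label{eq:q}\\
t_i&=(1+\kappa)\,a_iP\big(A,\lambda(x_{i+1})\big)+\gamma\left(\frac{x_i^p}{\eta}-\beta x_i^{p-1}x_{i+1}\right).\label{eq:t}
\end{align}
The message $(0,0)$ is secure.

The terms in $\gamma$ form a small side market. At $\beta=0$ it is, up to scale, the constant mark-up tariff of Bergemann, Heumann and Morris (2023). The term in $\beta$ adds a motive to coordinate. In the main market the benchmark price is marked up by the factor $1+\kappa$. With quadratic cost,
\begin{equation*}
P\big(A,\lambda(x_{i+1})\big)=\frac{A+x_{i+1}}{2},
\end{equation*}
which is the average of the marginal cost of the total order and the neighbor's forecast.

\begin{theorem}[Profit Share Guarantee]\label{th:share}\quad\newline
Let $n\geq2$ and $\varepsilon>0$. There exist $\kappa$, $\gamma$ and $\beta$, depending only on $n$, $\eta$ and $\varepsilon$, such that the mechanism \eqref{eq:q}--\eqref{eq:t} has an equilibrium under every information structure, and every equilibrium yields
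\begin{equation*}
\E[\pi]\geq(\rho_n-\varepsilon)S(m).
\end{equation*}
\end{theorem}

\begin{proof}
\emph{Step 1: equilibrium.} With $y_i\triangleq(1-\beta)v_i+\beta x_{i+1}$, the utility of buyer $i$ is
\begin{equation*}
a_i\Big(v_i-(1+\kappa)P\big(A,\lambda(x_{i+1})\big)\Big)+\gamma\left(x_i^{p-1}y_i-\frac{x_i^p}{\eta}\right).
\end{equation*}
His order enters only the first term, and his forecast enters only the second. Equilibrium utilities are finite and the message $(0,1)$ is available, so $\E[y_i\mid s_i]<\infty$. As $p/\eta=p-1$, the unique optimal forecast is
\begin{equation}\label{eq:fore}
x_i=\E\left[(1-\beta)v_i+\beta x_{i+1}\mid s_i\right].
\end{equation}
This system is a contraction on a finite-dimensional space and has a unique solution, which is nonnegative.

By Proposition \ref{pr:tariff}, $P(A,\lambda)\geq\kappa_0A^{\eta-1}$ for some $\kappa_0>0$. There is thus a bound $\bar a$, depending on the information structure, such that any larger order is strictly worse than a zero order. Given the forecasts, the game with orders in $[0,\bar a]$ has finitely many types and continuous payoffs. It has a mixed equilibrium by Glicksberg (1952), and so the mechanism has an equilibrium. In every equilibrium, orders and forecasts are bounded.

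\emph{Step 2: two consequences of optimality.} Fix an equilibrium, and define
\begin{equation*}
D(x)\triangleq\sum_ix_i^{p-1}(x_i-x_{i+1}).
\end{equation*}
Young's inequality $x_i^{p-1}x_{i+1}\leq x_i^p/\eta+x_{i+1}^p/p$ shows that $D\geq0$, with equality only if all forecasts coincide. Multiplying \eqref{eq:fore} by $x_i^{p-1}$, taking expectations and summing gives
\begin{equation}\label{eq:foreid}
\sum_i\E[x_i^{p-1}v_i]=\sum_i\E[x_i^p]+\frac{\beta}{1-\beta}\E[D].
\end{equation}

Let $N_i(a,x)\triangleq P+(a_i/A)R$, evaluated at $(A,\lambda(x_{i+1}))$. A marginal increase of the order is not profitable, so $\E[v_i\mid s_i]\leq(1+\kappa)\E[N_i\mid s_i]$. Differentiation under the expectation is valid because $N_i$ is continuous and messages are bounded. We multiply by $\lambda(x_i)$ and use \eqref{eq:foreid}:
\begin{equation}\label{eq:foc}
\sum_i\E[\lambda(x_i)N_i]\geq\frac{\rho_n}{n(1+\kappa)}\left(\sum_i\E[x_i^p]+\frac{\beta}{1-\beta}\E[D]\right).
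\end{equation}

\emph{Step 3: a pointwise bound on profit.} Fix $\kappa\in(0,1/(2p))$ with $2p\kappa\rho_n\leq\varepsilon$, and let
\begin{equation*}
H(a,x)\triangleq\pi(a,x)-\sum_i\lambda(x_i)N_i(a,x)+\frac{\rho_n}{n}\left(\frac1\eta+\kappa\right)\sum_ix_i^p.
\end{equation*}
We claim that there are $C$ and $\gamma>0$ such that
\begin{equation}\label{eq:point}
H(a,x)+C\,D(x)\geq0\qquad\text{for all }(a,x)\in\R^{2n}_+\text{ and all }\beta\in[0,1].
\end{equation}

Both $H$ and $D$ are continuous, and both are multiplied by $\theta^\eta$ when $(a,x)$ is replaced by $(\theta a,\theta^{\eta-1}x)$. It suffices to prove \eqref{eq:point} on the compact set
\begin{equation*}
\Sigma\triangleq\Big\{(a,x)\in\R_+^{2n}:\sum_ia_i^\eta+\sum_ix_i^p=1\Big\}.
\end{equation*}
Let $H_0$ denote $H$ at $\gamma=0$; it does not depend on $\beta$. Where $D=0$, all forecasts equal some $\bar x$, and \eqref{eq:ode} and \eqref{eq:lambda} give
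\begin{equation*}
H_0=\kappa\left(AP(A,\lambda(\bar x))+\rho_n\bar x^{\,p}\right).
\end{equation*}
This is strictly positive on $\Sigma$. Hence $D$ is bounded away from zero on the compact set $\Sigma\cap\{H_0\leq0\}$, and for large $C$ the function $H_0+CD$ has a strictly positive minimum on $\Sigma$. As $\gamma\rightarrow0$, $H$ converges to $H_0$ uniformly on $\Sigma$ and uniformly in $\beta$. This proves \eqref{eq:point}.

\emph{Step 4: expected profit.} Choose $\beta<1$ so that $\rho_n\beta\geq Cn(1+\kappa)(1-\beta)$. We take expectations in \eqref{eq:point} and insert \eqref{eq:foc}. The coefficient on $\E[D]$ is nonnegative, and so
\begin{equation*}
\E[\pi]\geq\rho_n\left(\frac{1}{1+\kappa}-\frac1\eta-\kappa\right)\frac1n\sum_i\E[x_i^p]\geq\rho_n\left(\frac1p-2\kappa\right)\frac1n\sum_i\E[x_i^p].
\end{equation*}
Summing the expectations of \eqref{eq:fore} gives $\frac1n\sum_i\E[x_i]=m$. By Jensen's inequality, $\frac1n\sum_i\E[x_i^p]\geq m^p$. Therefore $\E[\pi]\geq\rho_n(1-2p\kappa)S(m)\geq(\rho_n-\varepsilon)S(m)$.
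\end{proof}

The mark-up $\kappa$ takes the place of a bound on the values. It gives the seller a margin at every scale, including on rare and very large orders. This margin absorbs the cost of the side market and of small disagreements among the forecasts.

\subsection{Upper Bound on the Profit Share}

The share $\rho_n$ cannot be improved, even by a seller who knows the information structure and selects the equilibrium.

\begin{theorem}[Minimax Information Structure]\label{th:upper}\quad\newline
For every $n\geq1$ and $\varepsilon>0$ there is an information structure with common values under which every equilibrium of every participation secure mechanism yields
\begin{equation*}
\E[\pi]\leq(\rho_n+\varepsilon)S(m).
\end{equation*}
\end{theorem}

\begin{proof}
Fix $h>0$ and a positive integer $\bar s$, and let $\omega\triangleq e^{-h}$. Let $G,G_1,\dots,G_n$ be independent geometric variables with $\Pr(G\geq k)=\omega^k$ for $k=0,1,\dots$. Buyer $i$ observes $s_i=\min\{G_i,\bar s\}$. The common value is $W(L)$, where
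\begin{equation*}
L\triangleq h\sum_is_i,\qquad W(y)\triangleq\E\left[(y+hG)^{\eta-1}\right].
\end{equation*}
Conditioning on whether $G=0$ gives
\begin{equation}\label{eq:W}
W(y)=(1-\omega)y^{\eta-1}+\omega W(y+h).
\end{equation}

We follow the virtual value argument of Myerson (1981). Let $U_i(k)$ be the equilibrium utility of buyer $i$ with signal $k$. Participation security gives $U_i(0)\geq0$. Signals are independent and type $k+1$ can imitate type $k$, so for $k<\bar s$,
\begin{equation*}
U_i(k+1)-U_i(k)\geq\E\left[\big(W(L+h)-W(L)\big)q_i\mid s_i=k\right].
\end{equation*}
Since $\Pr(s_i>k)/\Pr(s_i=k)=\omega/(1-\omega)$ for $k<\bar s$, summation by parts yields
\begin{equation*}
\E[U_i]\geq\frac{\omega}{1-\omega}\,\E\left[\big(W(L+h)-W(L)\big)q_i\,\mathbf 1\{s_i<\bar s\}\right].
\end{equation*}
With \eqref{eq:W}, we obtain $\E[t_i]\leq\E[\phi_iq_i]$, where $\phi_i=L^{\eta-1}$ if $s_i<\bar s$ and $\phi_i=W(L)$ otherwise. Hence
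\begin{equation}\label{eq:ub}
\E[\pi]\leq\E\left[S(\max_i\phi_i)\right]\leq\frac{\E[L^\eta]}{p}+\E\left[S(W(L))\,\mathbf 1\{\max_is_i=\bar s\}\right].
\end{equation}

We let $\bar s\rightarrow\infty$ and then $h\rightarrow0$. The last term vanishes in the first limit, because geometric variables have all moments. For the second limit, $hG$ is distributed as $h\lfloor Z_1/h\rfloor$. By dominated convergence, the right side of \eqref{eq:ub} tends to $\mu_n/p$, and
\begin{equation*}
m=\E[W(L)]\rightarrow\E[Z_{n+1}^{\eta-1}]=\frac{\Gamma(n+\eta)}{\Gamma(n+1)}=\frac{\mu_n}{n}.
\end{equation*}
The ratio of the bound to $S(m)$ therefore tends to $\mu_n/(\mu_n/n)^p=\rho_n$.
\end{proof}

Together with the known result for one buyer, the two theorems determine the optimal share for every $n$.

\begin{corollary}[Optimal Profit Share]\quad\newline
The supremum of the profit share across all mechanisms is $\rho_n$ if $n\geq2$, and $\eta^{-p}$ if $n=1$.
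\end{corollary}

\begin{proof}
For $n\geq2$, combine Theorems \ref{th:share} and \ref{th:upper}. For one buyer who knows his value, Bergemann, Heumann and Morris (2023, Theorems 1 and 2) prove two facts. The tariff $t=q^\eta$ earns $\eta^{-p}S(v)$ from each value $v$. Moreover, the infimum across value distributions of the ratio of optimal profit to $\E[S(v)]$ is $\eta^{-p}$.

Applying the first fact to the posterior mean, and then Jensen's inequality, shows that the share $\eta^{-p}$ is attained. Conversely, consider a mechanism with share $\rho'$, and select an equilibrium for each degenerate prior $v$. The expected quantities and transfers form an incentive compatible and individually rational menu that earns at least $\rho'S(v)$ from each $v$. The second fact gives $\rho'\leq\eta^{-p}$.
\end{proof}

We can evaluate the share for quadratic cost, for cubic cost, and in a large market:
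\begin{equation*}
\rho_n\big|_{\eta=2}=\frac{n}{n+1};\qquad\rho_n\big|_{\eta=3}=\frac{n}{\sqrt{(n+1)(n+2)}};\qquad\rho_n=1-\frac{\eta}{2n}+O(n^{-2}).
\end{equation*}
With quadratic cost and one buyer, the share is $\rho_1=1/2$ if the expected value is known and $1/4$ if it is not. With two buyers it is $2/3$ in both cases.

\section{Conclusion}

We showed that a seller with at least two buyers can approach the optimal informationally robust guarantee without knowing the prior. With bounded values, a single finite mechanism does so for all priors at once. With an iso-elastic cost, an explicit mechanism that refers to no scale of values approaches the optimal profit share, which we found in closed form.

Both constructions rest on one property of the beauty contest. Under a common prior, a strong coordination motive makes the buyers agree, uniformly across information structures, and acting on their forecasts remains nearly as good as acting on the prior expectation. The seller need not know the common prior, but the argument requires that the buyers have one.

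Several questions remain. Our mechanisms approach the optimal guarantees, and we have not shown that these are attained exactly. The list of candidates in Theorem \ref{th:main} comes from a compactness argument that gives no bound on its length. Finally, that theorem would extend to any compact set of value profiles on which the optimal guarantee is upper semicontinuous in the prior, and we do not know whether this always holds.

\section*{References}

\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=2pt}
\item Abreu, D., and H. Matsushima (1992): ``Virtual Implementation in Iteratively Undominated Strategies: Complete Information,'' \emph{Econometrica}, 60, 993--1008.
\item Bergemann, D., B. Brooks, and S. Morris (2016): ``Informationally Robust Optimal Auction Design,'' Cowles Foundation Discussion Paper.
\item Bergemann, D., T. Heumann, and S. Morris (2023): ``The Optimality of Constant Mark-Up Pricing,'' arXiv:2301.13827.
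\item Bergemann, D., and S. Morris (2016): ``Bayes Correlated Equilibrium and the Comparison of Information Structures in Games,'' \emph{Theoretical Economics}, 11, 487--522.
\item Bergemann, D., and K. Schlag (2008): ``Pricing without Priors,'' \emph{Journal of the European Economic Association}, 6, 560--569.
\item B\"orgers, T. (2015): \emph{An Introduction to the Theory of Mechanism Design}. Oxford University Press.
\item Brooks, B. (2013a): ``Surveying and Selling: Belief and Surplus Extraction in Auctions,'' working paper.
\item Brooks, B. (2013b): ``Extracting Common Knowledge: Strengthening a Folk Argument,'' working paper.
\item Brooks, B., and S. Du (2021a): ``Optimal Auction Design with Common Values: An Informationally Robust Approach,'' \emph{Econometrica}, 89, 1313--1360.
\item Brooks, B., and S. Du (2021b): ``Maxmin Auction Design with Known Expected Values,'' working paper.
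\item Brooks, B., and S. Du (2024): ``On the Structure of Informationally Robust Optimal Mechanisms,'' \emph{Econometrica}, 92, 1391--1438.
\item Caillaud, B., and J. Robert (2005): ``Implementation of the Revenue-Maximizing Auction by an Ignorant Seller,'' \emph{Review of Economic Design}, 9, 127--143.
\item Chen, J., B. Li, and Y. Li (2017): ``Information Elicitation for Bayesian Auctions,'' arXiv:1702.01416.
\item Du, S. (2018): ``Robust Mechanisms under Common Valuation,'' \emph{Econometrica}, 86, 1569--1588.
\item Glicksberg, I. (1952): ``A Further Generalization of the Kakutani Fixed Point Theorem, with Application to Nash Equilibrium Points,'' \emph{Proceedings of the American Mathematical Society}, 3, 170--174.
\item Golub, B., and S. Morris (2017): ``Expectations, Networks, and Conventions,'' working paper.
\item Hartline, J. (2026): ``Robustness in Mechanism Design,'' arXiv:2610.01805.
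\item Morris, S., and H. S. Shin (2002): ``Social Value of Public Information,'' \emph{American Economic Review}, 92, 1521--1534.
\item Myerson, R. (1981): ``Optimal Auction Design,'' \emph{Mathematics of Operations Research}, 6, 58--73.
\item Samet, D. (1998): ``Iterated Expectations and Common Priors,'' \emph{Games and Economic Behavior}, 24, 131--141.
\item Strassen, V. (1965): ``The Existence of Probability Measures with Given Marginals,'' \emph{Annals of Mathematical Statistics}, 36, 423--439.
\end{list}

\end{document}
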